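\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm,geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Gh}{\widehat{G}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ext}{\operatorname{ext}}

\begin{document}

\title{Generalized Spine Algebras and the Complemented Ideals of Abelian Group Algebras}
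\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For an arbitrary locally compact abelian group $G$, we determine which closed ideals of $A(G)\cong L^1(\Gh)$ are complemented as Banach subspaces. The hull of such an ideal is known to be a finite union of closed cosets from which relatively open cosets have been removed. To such a union we attach a generalized spine subalgebra of $B(G)$, whose spectrum is a finite semilattice of groups, and to each point of this spectrum we attach a finite simplicial complex. We prove that the ideal is complemented exactly when all of these complexes are acyclic over $\Q$. For $G=\R^m$, this says that the hull is uniformly locally acyclic. The problem had been solved in special cases, among them $\R$ and $\R^2$. We show by example that every finite simplicial complex occurs, up to homotopy, as the only possible obstruction for some ideal.
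\end{abstract}

\section{Introduction}

\subsection{Background and plan}

Let $G$ be a locally compact abelian group. Under the Fourier transform, the closed ideals of the Fourier algebra $A(G)$ are the closed translation-invariant subspaces of $L^1(\Gh)$. The \emph{complemented ideal problem} asks which of them are ranges of bounded linear projections. For discrete $G$, W.~Rudin \cite{Rud1} averaged the projection over the compact group $\Gh$ and deduced from Cohen's idempotent theorem that an ideal is complemented exactly when its hull lies in the coset ring. When $\Gh$ is not compact, a projection cannot in general be made to commute with translations. H.P.~Rosenthal \cite{Ros} showed in 1966 that the hull of a complemented ideal must nevertheless belong to the coset ring of $G_d$, the group $G$ made discrete. This condition characterizes the ideals whose annihilators are complemented in $L^\infty(\Gh)$ \cite{Gil, LRW}; see \cite{FKLS} for amenable groups. It does not suffice for the ideal itself to be complemented, as the hull $\Z\cup\sqrt2\,\Z$ in $\R$ shows.

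The problem was solved for $G=\R$ by D.~Alspach and A.~Matheson \cite{AM}. With J.~Rosenblatt they solved it for ideals with discrete hull, and developed methods that decide many further examples \cite{AMR}. Alspach then settled the case $G=\R^2$ \cite{Als}. To the best of our knowledge, no characterization has been found for general $G$, or even for $\R^3$. We give one here.

The obstruction lies at infinity. The two progressions above come arbitrarily close to each other without meeting. Three families of parallel lines in the plane may enclose arbitrarily small triangles. To record such behaviour one needs a compactification of $G$ that sees it, together with partitions of unity of controlled norm in the Fourier--Stieltjes algebra $B(G)$. Both can be described in terms of a construction of N.~Spronk, R.~Stokke and A.~Thamizhazhagan \cite{SST}. The spine of $B(G)$, due to J.~Inoue \cite{Ino} and J.L.~Taylor \cite{Tay} for abelian groups and to M.~Ilie and Spronk \cite{IS} in general, is built from all locally precompact topologies on $G$. In \cite{SST} one chooses instead a semilattice of such topologies to suit the question at hand. The resulting generalized spine algebra has a semilattice of groups as its spectrum, and homomorphisms of the algebra are described by fusing maps given on the separate strata. We choose the finite semilattice determined by the hull, and by analogy we use the word fusion for our patching of chain contractions.

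Section 2 contains the estimates and the Banach space facts that we need. In Section 3 we attach to a hull $E=E_1\cup\dots\cup E_n$ a generalized spine algebra $\fA$. Each $s$ in its spectrum has a \emph{nerve} $N_s$, which lists the intersections of the sets $E_i$ that have $s$ in their closure. In Section 4 we show that a nerve can have the homotopy type of any finite simplicial complex. In Section 5 we fuse contractions of the nerves into an approximate contraction of the Mayer--Vietoris complex of $E$. The main results are in Section 6. Theorems \ref{MainThm} and \ref{ClassThm} show that the ideal with hull $E$ is complemented if and only if every $N_s$ is rationally acyclic. Corollary \ref{EuclidCor} restates this for $\R^m$ in terms of the local homology of $E$ alone. Example \ref{FinalEx} shows that rational coefficients cannot be replaced by integers, and that it is not enough to test a bounded number of the sets $E_i$ at a time.

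Several ingredients are adapted from earlier work. Lemma \ref{CutoffLem}.2 is a quantitative form of Reiter's argument for averaging over a subgroup \cite{RS}, and Lemma \ref{LindLem} is an iteration of Lindenstrauss's lifting principle \cite{Lin}. The use of equicontinuity to rule out a projection follows the treatment of two progressions in \cite{Ros, AM}.

\subsection{Basic definitions}

We write $G$ additively and $\Gh$ multiplicatively. The set of neighbourhoods of $0$ in $G$ is $\cU$, and ``for small $U$'' means for all $U\in\cU$ contained in some fixed member of $\cU$. For a closed subgroup $H$, the quotient map is $q_H:G\to G/H$. Each $u\in B(G)$ has the form $u(x)=\int\chi(x)\,d\check u(\chi)$ for a unique $\check u\in M(\Gh)$, with $\|u\|=\|\check u\|$, and $u\in A(G)$ when $\check u\in L^1(\Gh)$. For $u\in A(G)$ and compact $Q\subseteq\Gh$, put
$$t_Q(u)=\int_{\Gh\setminus Q}|\check u(\chi)|\,d\chi .$$
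Finite direct sums of Banach spaces carry the $\ell^1$-norm, and on a finite sum of copies of $A(G)$ we define $t_Q$ by adding over the coordinates. A family in $A(G)$ is \emph{dominated} if there is one $f\in L^1(\Gh)$ with $|\check u|\le f$ for every member $u$. Such a family is uniformly equicontinuous, since $|u(x+y)-u(x)|\le\int|\chi(y)-1|f(\chi)\,d\chi$.

For closed $E\subseteq G$, let $I(E)$ be the ideal of functions in $A(G)$ that vanish on $E$, and give $A(E)=A(G)|_E$ the quotient norm. A set is \emph{elementary} if it is empty or has the form
\begin{equation}\label{ElemEq}
F=C\setminus(D_1\cup\dots\cup D_r),\qquad r\ge0,
\end{equation}
where $C$ is a coset of a closed subgroup $H$ and each $D_l\subseteq C$ is a coset of a relatively open subgroup $K_l$ of $H$. Such a set is closed. If $W_0\in\cU$ satisfies $(W_0-W_0)\cap H\subseteq K_l$ for all $l$, then
\begin{equation}\label{SepEq}
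(F+W_0)\cap(D_l+W_0)=\emptyset\qquad(1\le l\le r).
\end{equation}
Our starting point is the following theorem. Its first part is from \cite{Ros} and its second from \cite{Gil, Sch}.

\begin{thm}\label{KnownThm}
1. The hull of a complemented closed ideal of $A(G)$ belongs to the coset ring of $G_d$.

2. A closed set belongs to the coset ring of $G_d$ if and only if it is a finite union of elementary sets. For such a set $E$, the only closed ideal with hull $E$ is $I(E)$.
\end{thm}

A \emph{complex} on $[n]=\{1,\dots,n\}$ is a family $N$ of subsets of $[n]$ that contains $\emptyset$ and is closed under taking subsets. A $k$-cochain on $N$ is a family of complex numbers $c_J$, indexed by the sets $J\in N$ with $|J|=k$. The coboundary is
\begin{equation}\label{dEq}
(dc)_J=\sum_{p}(-1)^{p-1}c_{J\setminus\{j_p\}},\qquad J=\{j_1<j_2<\cdots\}.
\end{equation}
We call $N$ \emph{acyclic} if, for every $k\ge1$, each $k$-cochain $c$ with $dc=0$ is a coboundary. Equivalently, the reduced rational homology of $N$ vanishes in all degrees $\ge0$. A \emph{simplex} is the family of all subsets of some set. Every simplex, including $\{\emptyset\}$, is acyclic.

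Finally, we recall what we need from \cite{SST}. A \emph{locally precompact topology} $\tau$ on $G$ is one induced by a continuous homomorphism $\eta_\tau$ onto a dense subgroup of a locally compact group $G_\tau$. It gives a closed subalgebra $A_\tau(G)=A(G_\tau)\circ\eta_\tau$ of $B(G)$. The join $\sigma\vee\tau$ is again locally precompact, and $G_{\sigma\vee\tau}$ is the closure of the image of $G$ in $G_\sigma\times G_\tau$. If $\sigma\subseteq\tau$, there is a canonical homomorphism $\eta^\tau_\sigma:G_\tau\to G_\sigma$, and we write $\sigma\preceq\tau$ when it is proper. For a set $\cD$ of such topologies that is closed under joins, the \emph{generalized spine algebra} $A^*_\cD(G)$ is the closed span of the algebras $A_\tau(G)$, $\tau\in\cD$. The next three facts are contained in Propositions 2.2, 2.4 and 3.9 and Theorem 3.5 of \cite{SST}.
\begin{itemize}
\item[(S1)] The closed span of $A_\sigma(G)A_\tau(G)$ is $A_{\sigma\vee\tau}(G)$. If $\sigma\preceq\sigma'$, then $A_\sigma(G)\subseteq A_{\sigma'}(G)$ and $\sigma\vee\tau\preceq\sigma'\vee\tau$.
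\item[(S2)] If $A_\sigma(G)\cap A_\tau(G)\ne\{0\}$, then $\sigma,\tau\preceq\sigma\vee\tau$.
\item[(S3)] Suppose that $A^*_\cD(G)$ is spanned by finitely many algebras $A_\tau(G)$, $\tau\in\cB$, any two of which meet in $\{0\}$. Then its spectrum is the disjoint union of the groups $G_\tau$, $\tau\in\cB$. For $\sigma\in\cB$, a point $s\in G_\tau$ acts on $A_\sigma(G)$ as evaluation at $\eta^\tau_\sigma(s)$ if $\sigma\subseteq\tau$, and as zero otherwise.
\end{itemize}

\section{Preliminary results}

We begin with cut-off functions for elementary sets. Part 2 of the lemma says that they annihilate $I(F)$ in the limit, at a rate that depends only on the tails of the transforms.

\begin{lem}\label{CutoffLem}
Let $F$ be an elementary set. There are a constant $M_F$ and functions $\phi_{F,U}\in B(G)$, $U\in\cU$, for which the following statements hold.
\begin{enumerate}
\item We have $\|\phi_{F,U}\|\le M_F$ and $\phi_{F,U}=0$ off $F+U$. Moreover, $\phi_{F,U}=1$ on $F+W$ for some $W\in\cU$ depending on $U$.
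\item Let $Q\subseteq\Gh$ be compact and let $\eps>0$. Then, for small $U$,
$$\|\phi_{F,U}\,u\|\le\eps\|u\|+M_F\,t_Q(u)\qquad\text{for all }u\in I(F).$$
\item Restriction $A(G)\to A(F)$ has a bounded linear right inverse $\ext_F$.
\end{enumerate}
\end{lem}

\begin{proof}
For $F=\emptyset$ take $\phi_{F,U}=0$. Suppose next that $F=H$ is a closed subgroup, and put $\Lambda=H^\perp$. By \cite[Theorem 2.6.3]{Rud2} there is $v_U\in A(G/H)$ with $\|v_U\|\le2$ that equals $1$ near $0$ and vanishes off $q_H(U)$. Put $\phi_{H,U}=v_U\circ q_H$. Statement 1 is then clear.

The same theorem shows that each $w\in A(G/H)$ with $w(0)=0$ is a limit of functions that vanish near $0$. Hence $\|v_Uw\|\to0$ as $U$ shrinks, uniformly for $w$ in a norm-compact set of such functions. Fix $v\in A(G/H)$ equal to $1$ near $0$, so that $v_U=vv_U$ for small $U$. The map $\lambda\mapsto(1-\lambda)v$ is continuous from $\Lambda$ to $A(G/H)$, and therefore
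\begin{equation}\label{ReiterEq}
\|(1-\lambda)\phi_{H,U}\|\to0\quad\text{uniformly for $\lambda$ in compact subsets of }\Lambda .
\end{equation}

Let $\beta$ be a Bruhat function for $\Lambda$ \cite[Section 8.1]{RS}. Thus $\beta\ge0$ is continuous on $\Gh$, we have $\int_\Lambda\beta(\chi\lambda)\,d\lambda=1$ for every $\chi$, and the support of $\beta$ meets $Q\Lambda$ in a compact set whenever $Q$ is compact. Restriction $A(G)\to A(H)$ corresponds to the map $L^1(\Gh)\to L^1(\Gh/\Lambda)$ that integrates over cosets of $\Lambda$. Pulling a function back to $\Gh$ and multiplying by $\beta$ gives an isometric right inverse. This proves statement 3.

For $u\in I(H)$ and $\lambda\in\Lambda$, define $u_\lambda$ by $\check u_\lambda(\chi)=\beta(\chi\lambda)\check u(\chi)$. Then $\int_\Lambda\|u_\lambda\|\,d\lambda=\|u\|$, and $\int_\Lambda u_\lambda\,d\lambda=u$ as a Bochner integral in $A(G)$. The function $\lambda u_\lambda$ corresponds to $\chi\mapsto\beta(\chi)\check u(\chi\lambda^{-1})$. Since $u|_H=0$, it follows that $\int_\Lambda\lambda u_\lambda\,d\lambda=0$. Hence $u=\int_\Lambda(1-\lambda)u_\lambda\,d\lambda$, and
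$$\|\phi_{H,U}\,u\|\le\int_{\Gh}|\check u(\chi)|\,\kappa_U(\chi)\,d\chi,\qquad\text{where}\quad\kappa_U(\chi)=\int_\Lambda\|(1-\lambda)\phi_{H,U}\|\,\beta(\chi\lambda)\,d\lambda .$$
We have $\kappa_U\le4$ everywhere. For $\chi\in Q$, the last integrand is supported in a compact subset of $\Lambda$ that depends only on $Q$. So $\kappa_U\le\eps$ on $Q$ for small $U$, by (\ref{ReiterEq}). This proves statement 2 with $M_H=4$. Translation on $G$ does not change $|\check u|$, so all three statements hold for closed cosets, with the same constant.

Now let $F$ be as in (\ref{ElemEq}), take $W_0$ as in (\ref{SepEq}), and put $e=\prod_l(1-\phi_{D_l,W_0})$. Then $e=1$ on $F+W_0$, and there is $W_1\in\cU$ such that $e=0$ on every $D_l+W_1$. Define $\phi_{F,U}=e\,\phi_{C,U\cap W_1}$. If $\phi_{F,U}(x)\ne0$, then $x\in c+(U\cap W_1)$ for some $c\in C$, and $c$ lies in no $D_l$. Statement 1 follows.

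For statement 2, choose a compact $Q_0$ with $|\check e|(\Gh\setminus Q_0)\le\eps$. If $u\in I(F)$, then $eu\in I(C)$ and $t_{QQ_0}(eu)\le\eps\|u\|+\|e\|\,t_Q(u)$. The estimate for the coset $C$ gives, for small $U$,
$$\|\phi_{F,U}\,u\|\le\eps\|e\|\,\|u\|+4\eps\|u\|+4\|e\|\,t_Q(u),$$
which suffices. Lastly, $(eu)|_C$ depends only on $u|_F$ and agrees with $u$ on $F$. This defines a bounded map $A(F)\to A(C)$, and we compose it with $\ext_C$ to obtain statement 3.
\end{proof}

We use three standard properties of $L^1$-spaces \cite[Chapters II and IV]{Schae}. An $L^1$-space is complemented in its bidual. Its dual is injective, that is, complemented in every Banach space that contains it isomorphically. For every bounded operator $T$ between $L^1$-spaces, there is a positive operator $P$ with $|Tf|\le P|f|$ for all $f$. In particular, a bounded operator on $A(G)$ takes dominated families to dominated families.

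\begin{lem}\label{BandLem}
Let $T:L\to L'$ be a bounded operator between finite direct sums of copies of $A(G)$, and let $\eps>0$. Then $L$ is the $\ell^1$-direct sum of closed subspaces $L_i$, for each of which there is a compact $Q_i\subseteq\Gh$ with $t_{Q_i}(Tu)\le\eps\|u\|$ for all $u\in L_i$.
\end{lem}

\begin{proof}
Write $L=L^1(\Omega,\mu)$ and take $P$ as above. Call a set $\Omega'$ of finite positive measure \emph{good} if $L^1(\Omega')$ satisfies the required estimate for some compact set.

Every set $\Omega''$ of finite positive measure contains a good set. Indeed, for compact $Q$ there is a nonnegative $g_Q\in L^\infty(\Omega'')$ with $t_Q(Pf)=\int fg_Q\,d\mu$ for all nonnegative $f\in L^1(\Omega'')$. For large $Q$ we have $\int g_Q\,d\mu=t_Q(P1_{\Omega''})<\eps\mu(\Omega'')$. Then $\{g_Q\le\eps\}$ has positive measure and is good.

Choose a maximal family of good sets $\Omega_i$ that are pairwise disjoint up to null sets. A set of finite measure meets only countably many of them in positive measure, and by maximality these cover it almost everywhere. Hence $L$ is the $\ell^1$-direct sum of the spaces $L^1(\Omega_i)$.
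\end{proof}

\begin{lem}\label{LindLem}
Let $\cC^0\to\cC^1\to\dots\to\cC^n\to0$ be a sequence of Banach spaces and bounded maps that is exact at $\cC^k$ for every $k\ge1$. Let $\cZ^k\subseteq\cC^k$ be the kernel of the map leaving $\cC^k$. Suppose that each $\cC^k$ is isomorphic to a complemented subspace of an $L^1$-space and that $\cZ^0$ is complemented in its bidual. Then $\cZ^k$ is complemented in $\cC^k$ for every $k$.
\end{lem}

\begin{proof}
With $\cZ^{n+1}=0$, we have exact sequences $0\to\cZ^k\to\cC^k\to\cZ^{k+1}\to0$. If $(\cZ^{k+1})^*$ is injective, then the dual sequence splits. In that case $(\cZ^k)^*$ is isomorphic to a complemented subspace of $(\cC^k)^*$, so it is injective too. By downward induction, every restriction map $(\cC^k)^*\to(\cZ^k)^*$ has a bounded linear right inverse. Its adjoint gives a bounded map $\cC^k\to(\cZ^k)^{**}$ that extends the canonical embedding of $\cZ^k$.

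Consequently, if $\cZ^k$ is complemented in its bidual, then it is complemented in $\cC^k$. In that case $\cZ^{k+1}$ is isomorphic to a complemented subspace of $\cC^k$, hence of an $L^1$-space, and so it is complemented in its own bidual. Upward induction completes the proof.
\end{proof}

\section{The spine algebra of a hull and its spectrum}

A \emph{presentation} of a closed set $E$ is an expression
$$E=E_1\cup\dots\cup E_n,\qquad E_i=C_i\setminus\bigcup_l D_{i,l},$$
with each $E_i$ written as in (\ref{ElemEq}). Fix a presentation. Let $\cH$ be the finite family consisting of $G$ and all intersections of the subgroups of which the $C_i$ and $D_{i,l}$ are cosets. For $J\subseteq[n]$, put $C_J=\bigcap_{i\in J}C_i$ and $E_J=\bigcap_{i\in J}E_i$, with $C_\emptyset=E_\emptyset=G$. When $C_J\ne\emptyset$,
\begin{equation}\label{EJEq}
E_J=C_J\setminus\bigcup_{i\in J}\bigcup_l\,(D_{i,l}\cap C_J).
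\end{equation}
After empty terms are discarded, this has the form (\ref{ElemEq}) with all subgroups in $\cH$. We abbreviate $\phi_{E_J,U}$ to $\phi_{J,U}$.

\subsection{Spectrum and nerves}

For $H\in\cH$, let $\sigma_H$ be the locally precompact topology induced by $q_H$. Let $\cD$ be the finite set of all joins of these topologies, and put
$$\fA=A^*_\cD(G),\qquad\Delta=\Delta(\fA).$$
By (S1), $\fA$ is the closed algebra generated by the algebras $A(G/H)\circ q_H$, $H\in\cH$. It is unital because $G\in\cH$, so its spectrum $\Delta$ is compact. By their construction, the functions $\phi_{J,U}$ lie in $\fA$.

Evaluation gives a continuous map $G\to\Delta$. We suppress it from the notation, although it need not be injective, and we write $\overline X$ for the closure in $\Delta$ of the image of a set $X\subseteq G$. A point $s\in\Delta$ restricts on $A(G/H)\circ q_H$ either to evaluation at a point $s_H\in G/H$ or to zero. In the second case we write $s_H=\infty$.

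\begin{prop}\label{SpecProp}
1. The map $s\mapsto(s_H)_{H\in\cH}$ embeds $\Delta$ in the product of the one-point compactifications $G/H\cup\{\infty\}$, and $\overline G=\Delta$.

2. Let $\cB$ be the set of maximal elements of $(\cD,\preceq)$. Then $\Delta$ is the disjoint union of the groups $G_\tau$, $\tau\in\cB$. If $s\in G_\tau$, then $s_H=\eta^\tau_{\sigma_H}(s)$ when $\sigma_H\subseteq\tau$, and $s_H=\infty$ otherwise.
\end{prop}

\begin{proof}
1. The map is continuous and injective on a compact space, so it is an embedding. Suppose that some basic neighbourhood $\prod_H W_H$ of $(s_H)$ misses the image of $G$. By regularity of $A(G/H)$, there is $u_H\in A(G/H)+\mathbb{C}1$ that equals $1$ at $s_H$ and vanishes off $W_H$. Then $u=\prod_H u_H\circ q_H$ is the zero function while $s(u)=1$, which is impossible.

2. By (S1), the algebras $A_\tau(G)$, $\tau\in\cB$, span $\fA$. By (S2) and maximality, any two of them meet in $\{0\}$. So (S3) applies. Given $H\in\cH$, choose $\sigma\in\cB$ with $\sigma_H\preceq\sigma$. It remains to see that $\sigma_H\subseteq\tau$ implies $\sigma\subseteq\tau$, for $\tau\in\cB$. By (S1), $\tau=\sigma_H\vee\tau\preceq\sigma\vee\tau$, and maximality gives $\sigma\vee\tau=\tau$.
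\end{proof}

\begin{dfn}
The \emph{nerve} of the presentation at $s\in\Delta$ is the complex
$$N_s=\{J\subseteq[n]:s\in\overline{E_J}\}.$$
\end{dfn}

We say that a net in $G$ \emph{approaches} a set $F$ if it is eventually in $F+U$ for every $U\in\cU$. It \emph{avoids} $F$ if it is eventually outside $F+U$ for some $U\in\cU$.

\begin{lem}\label{NerveLem}
Let $(x_\alpha)$ be a net in $G$ that converges to $s\in\Delta$.
\begin{enumerate}
\item The net approaches $E_J$ if $J\in N_s$, and avoids $E_J$ if $J\notin N_s$.
\item Suppose that $E_J$ is written as in (\ref{ElemEq}), with $H,K_1,\dots,K_r\in\cH$. Then $J\in N_s$ if and only if $s_H=C$ and $s_{K_l}\ne D_l$ for every $l$.
\end{enumerate}
\end{lem}

\begin{proof}
The case $C_J=\emptyset$ is trivial, so write $E_J$ as in statement 2. For $K\in\cH$ we have $q_K(x_\alpha)\to s_K$. Thus the net approaches a coset $D$ of $K$ if $s_K=D$, and avoids it otherwise.

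If the condition in statement 2 holds, then for small $U$ the net is eventually in $C+U$ and outside every $D_l+U$. Hence it approaches $E_J$. If the condition fails, the net either avoids $C$ or approaches some $D_l$. In both cases it avoids $E_J$, the second by (\ref{SepEq}).

It remains to compare the condition with membership of $N_s$. If $s\in\overline{E_J}$, we apply the previous paragraph to a net in $E_J$ converging to $s$ and see that the condition holds. Conversely, if $(x_\alpha)$ approaches $E_J$, then some subnet differs from a net in $E_J$ by a net tending to $0$. The functions in $\fA$ are uniformly continuous, so this net in $E_J$ also converges to $s$.
\end{proof}

Applying the lemma to a constant net, we see that $N_x=\{J:x\in E_J\}$ for $x\in G$. This is a simplex, so a nerve can fail to be acyclic only at a point outside the image of $G$. Proposition \ref{SpecProp}.2 and Lemma \ref{NerveLem}.2 show how to read off all the nerves from finitely many locally compact groups. Here is the simplest case.

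\begin{cor}\label{SimplexCor}
Suppose that $\sigma_H\vee\sigma_K=\sigma_{H\cap K}$ for all $H,K\in\cH$. Then every $N_s$ is a simplex. The hypothesis holds if $G$ is discrete. It also holds if $G$ is $\sigma$-compact and $H+K$ is closed for all $H,K\in\cH$.
\end{cor}

\begin{proof}
Here $\cD=\{\sigma_H:H\in\cH\}$, so each $s\in\Delta$ is a point $x+H$ of one of the groups $G/H$. We have $s_K=x+K$ if $H\subseteq K$, and $s_K=\infty$ otherwise. Thus, for a coset $D$ of $K\in\cH$, we have $s_K=D$ exactly when $x+H\subseteq D$. By (\ref{EJEq}) and Lemma \ref{NerveLem}.2, $J\in N_s$ if and only if, for each $i\in J$, the coset $x+H$ lies in $C_i$ and in none of the $D_{i,l}$. This describes a simplex.

The hypothesis is clear for discrete $G$. In general, the image of $G$ in $G/H\times G/K$ is $\{(x+H,y+K):x-y\in H+K\}$, which is closed when $H+K$ is closed. If $G$ is also $\sigma$-compact, the open mapping theorem identifies this image topologically with $G/(H\cap K)$.
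\end{proof}

\subsection{Nerves in Euclidean space}

Let $B(x,r)$ denote the closed ball in $\R^m$, and let $\widetilde H_k$ denote reduced singular homology.

\begin{dfn}
A closed set $E\subseteq\R^m$ is \emph{uniformly locally acyclic} if for every $\eps>0$ there is $\delta\in(0,\eps]$ such that the map
$$\widetilde H_k(E\cap B(x,\delta);\Q)\to\widetilde H_k(E\cap B(x,\eps);\Q)$$
induced by inclusion is zero, for all $x\in\R^m$ and all $k\ge0$.
\end{dfn}

We use the nerve theorem in the following form \cite[Section 3]{BKRR}. Given finitely many compact convex sets in Euclidean space, choose a point in each nonempty intersection of them. The resulting piecewise linear map from the barycentric subdivision of their nerve to their union is a homotopy equivalence.

\begin{prop}\label{ULAProp}
Let $G=\R^m$. Then $N_s$ is acyclic for every $s\in\Delta$ if and only if $E$ is uniformly locally acyclic.
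\end{prop}

\begin{proof}
Each $E_i$ is a union of parallel affine subspaces whose mutual distances are bounded below. So there is $r_0>0$ such that every $E_i\cap B(x,r)$ with $r\le r_0$ is compact and convex, possibly empty. The nerve of these sets is
$$N(x,r)=\{J:E_J\cap B(x,r)\ne\emptyset\}.$$
Choosing in $E_J$ the point nearest to $x$, we get homotopy equivalences between $N(x,r)$ and $E\cap B(x,r)$ that commute with the inclusions as $r\le r_0$ increases. It is enough to test the definition for $\eps\le r_0$, so we may replace $E\cap B(x,r)$ by $N(x,r)$.

Suppose that all $N_s$ are acyclic and that the definition fails for some $\eps\le r_0$. Then there are points $x_j$ and numbers $\delta_j\to0$ such that $N(x_j,\delta_j)\subseteq N(x_j,\eps)$ induces a nonzero map. Pass to a subnet converging to $s\in\Delta$. By Lemma \ref{NerveLem}.1, eventually
$$N(x_j,\delta_j)\subseteq N_s\subseteq N(x_j,\eps).$$
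The map therefore factors through the zero space, a contradiction.

Conversely, let $E$ be uniformly locally acyclic and let $x_\alpha\to s$. Choose $\eps\le r_0$ so that, eventually, $x_\alpha$ has distance greater than $\eps$ from every $E_J$ with $J\notin N_s$. Take the corresponding $\delta$. Eventually $N(x_\alpha,\delta)=N_s=N(x_\alpha,\eps)$, so the identity map of $\widetilde H_k(N_s;\Q)$ is zero for all $k\ge0$.
\end{proof}

\section{Omnibus example}

We now show that the nerves at infinity are topologically unrestricted, even for unions of closed subgroups of Euclidean space. For $P\subseteq[m]$, define a closed subgroup of $\R^{m+2}$ by
$$H_P=\Big\{(k,l,y)\in\Z\times\Z\times\R^m:\ y_i=0\text{ for }i\notin P,\ \ \sum_i y_i=k+l\sqrt2\Big\}.$$
Then $H_P\cap H_{P'}=H_{P\cap P'}$ and $H_\emptyset=\{0\}$. Let $\Sigma\ne\{\emptyset\}$ be a complex on $[m]$, with nonempty members $P_1,\dots,P_n$. We consider the presentation
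$$E_\Sigma=H_{P_1}\cup\dots\cup H_{P_n}.$$

\begin{thm}\label{OmnibusThm}
Every nerve of this presentation is a simplex or is homotopy equivalent to $\Sigma$, and some nerve is homotopy equivalent to $\Sigma$.
\end{thm}

\begin{proof}
For nonempty $J$, put $P_J=\bigcap_{i\in J}P_i$, so that $E_J=H_{P_J}$. Let $N_s\ne\{\emptyset\}$. Then $s$ is the limit of a net $x_\alpha=(k_\alpha,l_\alpha,y_\alpha)$ in $H_{[m]}$. After passing to a subnet, each coordinate of $y_\alpha$ either tends to $0$ or is bounded away from $0$. Let $R$ be the set of coordinates of the second kind.

For $P\ne\emptyset$, the net approaches $H_P$ if and only if $R\subseteq P$. The condition is clearly necessary. If it holds, we reach $H_P$ by setting the coordinates of $y_\alpha$ outside $P$ to zero and adding their sum to one coordinate in $P$. The net approaches $H_\emptyset$ if and only if $x_\alpha\to0$.

If $R\ne\emptyset$ or $x_\alpha\to0$, it follows that $N_s$ is the simplex on $\{i:R\subseteq P_i\}$. Otherwise, a nonempty $J$ belongs to $N_s$ exactly when $P_J\ne\emptyset$. Then $N_s$ is the nerve of the cover of $\Sigma$ by its closed faces, which is homotopy equivalent to $\Sigma$.

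To see that the last case occurs, take nonzero pairs $(k_j,l_j)$ with $k_j+l_j\sqrt2\to0$. Let $y_j$ have this number in a coordinate that is a vertex of $\Sigma$, and zero elsewhere. Any cluster point in $\Delta$ of the points $(k_j,l_j,y_j)$ will do.
\end{proof}

\begin{ex}\label{GridEx}
Let $\theta\in\R^m$ have no zero coordinate. Let $E^\theta$ be the union of the $m+1$ closed subgroups
$$\{x:x_1\in\Z\},\quad\dots,\quad\{x:x_m\in\Z\},\quad\{x:\theta\cdot x\in\Z\}.$$
If $\theta\in\Q^m$, then all members of $\cH$ contain $p\Z^m$ for a common denominator $p$. They are compact modulo $p\Z^m$, so their sums are closed, and every nerve is a simplex by Corollary \ref{SimplexCor}.

If $\theta\notin\Q^m$, choose $x^{(j)}\in\Z^m$ such that the distance from $\theta\cdot x^{(j)}$ to $\Z$ is nonzero and tends to $0$. This sequence approaches the intersection of any $m$ of the subgroups, as one sees by adjusting at most one coordinate. It stays at distance at least $1$ from the intersection of all of them. At any cluster point, the nerve is therefore the boundary of an $m$-dimensional simplex, which is not acyclic.
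\end{ex}

\section{Fusions of local contractions}

We return to an arbitrary $G$ and a fixed presentation of $E$. For $k\ge0$, put
$$\cC^k=\bigoplus_{|J|=k}A(E_J),\qquad\cL^k=\bigoplus_{|J|=k}A(G).$$
Formula (\ref{dEq}) defines $d:\cL^k\to\cL^{k+1}$. It also defines $d:\cC^k\to\cC^{k+1}$, once each term is restricted to $E_J$. The result is the \emph{Mayer--Vietoris complex} of the presentation. Let $\cZ^k$ be the kernel of $d$ on $\cC^k$. Then
$$\cC^0=A(G),\qquad\cZ^0=I(E),\qquad\cZ^n=\cC^n .$$
Restriction $r:\cL^k\to\cC^k$ commutes with $d$, and by Lemma \ref{CutoffLem}.3 it has a bounded linear right inverse $\ext$. So $\cC^k$ is isomorphic to a complemented subspace of the $L^1$-space $\cL^k$.

The constants $M_1$, $M_2$ and $M$ below depend only on the presentation and on these fixed choices. Our first step is a partition of unity indexed by the nerves. It is important that its norm stays bounded as the supports shrink.

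\begin{lem}\label{PartitionLem}
Let $X\subseteq G$, let $\cN=\{N_s:s\in\overline X\}$, and let $U\in\cU$. There are functions $\pi_N\in\fA$, $N\in\cN$, with $\|\pi_N\|\le M_1$, such that
\begin{enumerate}
\item $\sum_N\pi_N=1$ on $X$;
\item $\pi_N=0$ on $X\cap E_J$ whenever $J\notin N$;
\item whenever $J\in N$, we have $\pi_N=\rho\,\phi_{J,V}$ for some $V\subseteq U$ in $\cU$ and some $\rho\in\fA$ with $\|\rho\|\le M_1$.
\end{enumerate}
\end{lem}

\begin{proof}
List $\cN$ as $N_1,\dots,N_p$ in order of nonincreasing cardinality. We choose neighbourhoods $U_i\subseteq U$ in turn, and put
$$\psi_i=\prod_{J\in N_i}\phi_{J,U_i},\qquad\pi_{N_i}=\psi_i\prod_{j<i}(1-\psi_j).$$
There are only finitely many complexes on $[n]$, so the norm bounds and statement 3 hold for any choice. If $x\in X$, then $N_x=N_i$ for some $i$, and $\psi_i(x)=1$. Since $1-\sum_i\pi_{N_i}=\prod_i(1-\psi_i)$, statement 1 also holds for any choice.

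Suppose that $U_1,\dots,U_{i-1}$ have been chosen and that no choice of $U_i$ gives statement 2 for $N_i$. Then for each $V\subseteq U$ in $\cU$ there are $J_V\notin N_i$ and $x_V\in X\cap E_{J_V}$ such that
$$x_V\in E_J+V\ \text{ for all }J\in N_i,\qquad\psi_j(x_V)\ne1\ \text{ for all }j<i .$$
Pass to a subnet along which $J_V=J_0$ is constant and $x_V\to s\in\overline X$. By Lemma \ref{NerveLem}.1, $N_s\supseteq N_i\cup\{J_0\}$, so $N_s=N_j$ for some $j<i$. The subnet approaches $E_J$ for every $J\in N_j$, and $\phi_{J,U_j}=1$ on $E_J+W$ for some $W\in\cU$. Hence $\psi_j(x_V)=1$ eventually, a contradiction.
\end{proof}

For each acyclic complex $N$ on $[n]$, linear algebra provides maps $h_N$ from $k$-cochains to $(k-1)$-cochains with $dh_N+h_Nd=\mathrm{id}$ in every degree $k\ge1$. We fix such a contraction for each $N$. Its matrix also defines $h_N:\cL^k\to\cL^{k-1}$: it acts on the coordinates indexed by $N$, and we put $(h_Nu)_J=0$ for $J\notin N$. Because $N$ is closed under subsets,
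\begin{equation}\label{HomotopyEq}
(dh_Nu)_J=u_J-(h_Ndu)_J\qquad(u\in\cL^k,\ J\in N,\ |J|=k\ge1).
\end{equation}
The \emph{fusion} of these contractions is $\sum_N\pi_Nh_N$.

\begin{prop}\label{FusionProp}
Let $X\subseteq G$ be such that $N_s$ is acyclic for every $s\in\overline X$. Let $a\in B(G)$ vanish off $X$, with $\|a\|\le1$. For each $k\ge1$, each compact $Q\subseteq\Gh$ and each $\eps>0$, there is a linear map $S:\cZ^k\to\cC^{k-1}$ with $\|S\|\le M$ such that
$$\|af-dSf\|\le\eps\|f\|+M\,t_Q(d\ext f)\qquad(f\in\cZ^k).$$
\end{prop}

\begin{proof}
Take $U\in\cU$, to be specified below, and let the functions $\pi_N$ be given by Lemma \ref{PartitionLem}. For $f\in\cZ^k$, put $u=\ext f$ and
$$Sf=r\Big(a\sum_{N\in\cN}\pi_N\,h_Nu\Big).$$
The norm of $S$ has a bound that depends only on the presentation.

Fix $J$ with $|J|=k$. On $E_J$, the function $a\pi_N$ vanishes unless $J\in N$, and so $\sum_{N\ni J}a\pi_N=a$ there. Using (\ref{HomotopyEq}), we find that on $E_J$
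$$(dSf)_J=\sum_{N\ni J}a\pi_N\,(dh_Nu)_J=af_J-\sum_{N\ni J}a\pi_N\,(h_Ndu)_J .$$
Each $(h_Ndu)_J$ is a fixed linear combination of the functions $(du)_{J'}$ with $J'\in N$ and $|J'|=k+1$. By Lemma \ref{PartitionLem}.3, it follows that
$$\|af-dSf\|\le M_2\max_{|J'|=k+1}\ \sup_{V\subseteq U}\|\phi_{J',V}\,(du)_{J'}\| ,$$
where the right side is $0$ if $k=n$. Since $r\,du=df=0$, we have $(du)_{J'}\in I(E_{J'})$. Also $\|du\|\le\|d\ext\|\,\|f\|$. Lemma \ref{CutoffLem}.2 now gives the required estimate, provided that $U$ is small enough in terms of $Q$ and $\eps$.
\end{proof}

The nerves at points of $G$ are always acyclic, so we obtain the following statement without any hypothesis on $E$.

\begin{cor}\label{ExactCor}
For every presentation, $d\,\cC^{k-1}=\cZ^k$ for all $k\ge1$.
\end{cor}

\begin{proof}
Let $f\in\cZ^k$ have norm $1$. Choose $a\in A(G)$ with compact support $X$, with $\|a\|\le1$ and $\|f-af\|\le1/4$. The image of $X$ in $\Delta$ is closed, so $N_s$ is a simplex for every $s\in\overline X$. Choose $Q$ with $M\,t_Q(d\ext f)\le1/8$, and take $\eps=1/8$. Proposition \ref{FusionProp} gives $g=Sf$ with $\|g\|\le M$ and $\|f-dg\|\le1/2$. As $f-dg\in\cZ^k$, we may repeat the argument and sum the resulting series.
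\end{proof}

\section{Complemented ideals}

\begin{thm}\label{MainThm}
Let $G$ be a locally compact abelian group, and let $E=E_1\cup\dots\cup E_n$ be a presentation of a closed subset of $G$. The following statements are equivalent:
\begin{itemize}
\item[(a)] $I(E)$ is complemented in $A(G)$;
\item[(b)] $I(E)$ is complemented in its bidual;
\item[(c)] $\cZ^k$ is complemented in $\cC^k$ for every $k\ge0$;
\item[(d)] the nerve $N_s$ is acyclic for every $s$ in the spectrum of $\fA$.
\end{itemize}
\end{thm}

\begin{proof}
Statement (a) implies (b) because $A(G)$ is complemented in its bidual. Statement (b) implies (c) by Corollary \ref{ExactCor} and Lemma \ref{LindLem}.

\smallskip

Suppose that (c) holds, and let $k\ge1$. By Corollary \ref{ExactCor} and the open mapping theorem, there is a bounded linear map $h:\cC^k\to\cC^{k-1}$ with $dhf=f$ for all $f\in\cZ^k$. Let $s\in\Delta$, and let $c$ be a $k$-cochain on $N_s$ with $dc=0$. Put $c_J=0$ for $J\notin N_s$. For $w\in A(G)$, let $cw\in\cC^k$ have coordinates $c_Jw|_{E_J}$. Define a bounded operator
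$$T:A(G)\to\cL^{k-1},\qquad Tw=\ext h(cw).$$

Take a net $x_\alpha\to s$ in $G$. By Lemma \ref{NerveLem}.1, there is $U\in\cU$ such that
$$\psi=\prod_{J\notin N_s}(1-\phi_{J,U})$$
satisfies $\psi(x_\alpha)=1$ eventually. Fix $w\in A(G)$ with $w(0)=1$, and put $w_\alpha(x)=\psi(x)\,w(x-x_\alpha)$. Then $w_\alpha(x_\alpha)=1$ eventually. The family $(w_\alpha)$ is dominated, since $|\check w_\alpha|\le|\check\psi|*|\check w|$.

The coordinate of $d(cw_\alpha)$ at a set $J\in N_s$ is zero because $dc=0$. Its coordinate at a set $J\notin N_s$ is zero because $\psi$ vanishes on $E_J$. Hence $cw_\alpha\in\cZ^k$, and so $cw_\alpha=r\,dTw_\alpha$. In other words, for $|J|=k$ the function
$$z_{\alpha,J}=c_Jw_\alpha-(dTw_\alpha)_J$$
vanishes on $E_J$. For fixed $J$, these functions are the images of the $w_\alpha$ under a single bounded operator on $A(G)$. They therefore form a dominated, hence uniformly equicontinuous, family.

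If $J\in N_s$, then $(x_\alpha)$ approaches $E_J$, so $z_{\alpha,J}(x_\alpha)\to0$. Let $b_\alpha$ be the $(k-1)$-cochain on $N_s$ obtained by evaluating the coordinates of $Tw_\alpha$ at $x_\alpha$. We have shown that $db_\alpha\to c$. The coboundaries form a subspace of a finite-dimensional space, so $c$ is a coboundary. This proves (d).

\smallskip

Suppose that (d) holds. We claim that, for $k\ge1$, every bounded operator $T:\cL^k\to\cZ^k$ has the form $dR$ for some bounded operator $R:\cL^k\to\cC^{k-1}$. We may assume that $\|T\|=1$. Lemma \ref{BandLem}, applied to $d\circ\ext\circ T$, writes $\cL^k$ as an $\ell^1$-direct sum of subspaces $L_i$ and provides compact sets $Q_i$ with
$$M\,t_{Q_i}(d\ext Tu)\le\tfrac14\|u\|\qquad(u\in L_i).$$
Let $S_i$ be given by Proposition \ref{FusionProp} for $X=G$, $a=1$, $Q=Q_i$ and $\eps=1/4$. Define $R_1$ to be $S_iT$ on $L_i$. The norm of an operator on an $\ell^1$-direct sum is the supremum of its norms on the summands, so
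$$\|R_1\|\le M\qquad\text{and}\qquad\|T-dR_1\|\le\tfrac12 .$$
The operator $T-dR_1$ again takes values in $\cZ^k$. Repeating the construction and summing the series proves the claim.

Now suppose that $k\ge1$ and that $P$ is a bounded projection of $\cC^k$ onto $\cZ^k$. Apply the claim to $T=Pr$, and put $h=R\circ\ext$. Then $dhf=f$ for $f\in\cZ^k$, so $\mathrm{id}-hd$ is a bounded projection of $\cC^{k-1}$ onto $\cZ^{k-1}$. Starting from $\cZ^n=\cC^n$ and descending, we reach a bounded projection of $\cC^0=A(G)$ onto $\cZ^0=I(E)$. This proves (a).
\end{proof}

In particular, statement (d) does not depend on the presentation. Combining Theorems \ref{KnownThm} and \ref{MainThm}, we obtain the solution of the complemented ideal problem.

\begin{thm}\label{ClassThm}
Let $G$ be a locally compact abelian group. A closed ideal of $A(G)\cong L^1(\Gh)$ is complemented if and only if its hull is a finite union of elementary sets and, for one (equivalently, every) presentation of the hull, all of the nerves $N_s$ are acyclic.
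\end{thm}

Proposition \ref{ULAProp} and Corollary \ref{SimplexCor} give the next two statements.

\begin{cor}\label{EuclidCor}
A closed translation-invariant subspace of $L^1(\R^m)$ is complemented if and only if its hull belongs to the coset ring of the discrete group $(\R^m)_d$ and is uniformly locally acyclic.
\end{cor}

\begin{cor}\label{ClosedSumCor}
Let $G$ be $\sigma$-compact, and let $E$ have a presentation for which $H+K$ is closed for all $H,K\in\cH$. Then $I(E)$ is complemented. In particular, this holds for every finite union of affine subspaces of $\R^m$.
\end{cor}

\begin{remark}
For discrete $G$, Corollary \ref{SimplexCor} shows that the condition on the nerves is automatic, and we recover Rudin's theorem \cite{Rud1}. A discrete subset of $\R^m$ is uniformly locally acyclic exactly when it is uniformly discrete. For $m=1$, Corollary \ref{EuclidCor} therefore says that a nonzero ideal is complemented exactly when its hull is a uniformly discrete member of the coset ring. This is the theorem of Alspach and Matheson \cite{AM}.
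\end{remark}

\begin{ex}\label{FinalEx}
1. By Example \ref{GridEx}, the ideal $I(E^\theta)$ is complemented in $A(\R^m)$ if and only if $\theta\in\Q^m$; compare \cite{AMR, Als} for the plane. On the other hand, any $m$ or fewer of the $m+1$ subgroups that make up $E^\theta$ can be carried, by a linear change of variables, to subgroups that contain $\Z^m$. By Corollary \ref{ClosedSumCor}, their union is the hull of a complemented ideal. So there is no number $p$, independent of the dimension, such that complementation follows from complementation for all unions of at most $p$ pieces.

\smallskip

\noindent 2. By Theorems \ref{OmnibusThm} and \ref{MainThm}, the ideal $I(E_\Sigma)$ is complemented in $A(\R^{m+2})$ if and only if the finite complex $\Sigma$ is rationally acyclic. Take $\Sigma$ to be a triangulation of the real projective plane. Then $I(E_\Sigma)$ is complemented. However, the proof of Proposition \ref{ULAProp} gives an $\eps>0$ with the following property: for each $\delta\in(0,\eps]$ there is a point $x$ at which the inclusion of $E_\Sigma\cap B(x,\delta)$ in $E_\Sigma\cap B(x,\eps)$ is a homotopy equivalence between spaces with fundamental group $\Z/2\Z$. Thus, in Corollary \ref{EuclidCor}, rational homology cannot be replaced by integral homology, and uniform local acyclicity cannot be replaced by uniform local contractibility.
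\end{ex}

\begin{thebibliography}{99}

\bibitem{Als} D.E. Alspach, A characterization of the complemented translation-invariant subspaces of $L^1(\R^2)$, {\it J. London Math. Soc.} (2) 31 (1985), 115--124.

\bibitem{AM} D.E. Alspach and A. Matheson, Projections onto translation-invariant subspaces of $L^1(\R)$, {\it Trans. Amer. Math. Soc.} 277 (1983), 815--823.

\bibitem{AMR} D.E. Alspach, A. Matheson and J. Rosenblatt, Projections onto translation-invariant subspaces of $L_1(G)$, {\it J. Funct. Anal.} 59 (1984), 254--292.

\bibitem{BKRR} U. Bauer, M. Kerber, F. Roll and A. Rolle, A unified view on the functorial nerve theorem and its variations, {\it Expo. Math.} 41 (2023), 125503.

\bibitem{FKLS} B. Forrest, E. Kaniuth, A.T.-M. Lau and N. Spronk, Ideals with bounded approximate identities in Fourier algebras, {\it J. Funct. Anal.} 203 (2003), 286--304.

\bibitem{Gil} J.E. Gilbert, On projections of $L^\infty(G)$ onto translation-invariant subspaces, {\it Proc. London Math. Soc.} (3) 19 (1969), 69--88.

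\bibitem{IS} M. Ilie and N. Spronk, The spine of a Fourier--Stieltjes algebra, {\it Proc. London Math. Soc.} (3) 94 (2007), 273--301; corrigendum, 104 (2012), 859--863.

\bibitem{Ino} J. Inoue, Some closed subalgebras of measure algebras and a generalization of P.J. Cohen's theorem, {\it J. Math. Soc. Japan} 23 (1971), 278--294.

\bibitem{Lin} J. Lindenstrauss, On a certain subspace of $\ell_1$, {\it Bull. Acad. Polon. Sci. S\'er. Sci. Math. Astronom. Phys.} 12 (1964), 539--542.

\bibitem{LRW} T.-S. Liu, A. van Rooij and J.-K. Wang, Projections and approximate identities for ideals in group algebras, {\it Trans. Amer. Math. Soc.} 175 (1973), 469--482.

\bibitem{RS} H. Reiter and J.D. Stegeman, {\it Classical Harmonic Analysis and Locally Compact Groups}, 2nd ed., Oxford University Press, 2000.

\bibitem{Ros} H.P. Rosenthal, Projections onto translation-invariant subspaces of $L^p(G)$, {\it Mem. Amer. Math. Soc.} 63 (1966).

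\bibitem{Rud1} W. Rudin, Projections on invariant subspaces, {\it Proc. Amer. Math. Soc.} 13 (1962), 429--432.

\bibitem{Rud2} W. Rudin, {\it Fourier Analysis on Groups}, Interscience, New York, 1962.

\bibitem{Schae} H.H. Schaefer, {\it Banach Lattices and Positive Operators}, Springer, Berlin, 1974.

\bibitem{Sch} B.M. Schreiber, On the coset ring and strong Ditkin sets, {\it Pacific J. Math.} 32 (1970), 805--812.

\bibitem{SST} N. Spronk, R. Stokke and A. Thamizhazhagan, (Generalized) spine subalgebras of Fourier--Stieltjes algebras and their homomorphisms, arXiv:2606.23982 (2026).

\bibitem{Tay} J.L. Taylor, {\it Measure Algebras}, CBMS Regional Conference Series in Mathematics 16, American Mathematical Society, Providence, RI, 1973.

\end{thebibliography}

\end{document}
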